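\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
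\newcommand{\loc}{\mathrm{loc}}

\title{Weak Limits of Fractional Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fractional harmonic maps into spheres are stable under weak convergence. This
paper determines when the sphere can be replaced by an arbitrary closed
manifold: for the order $0<s\le 1$ and a $d$-dimensional domain, this is
possible if and only if $d\le 2s$. For all $d>2s$ we construct weakly
$s$-harmonic maps of bounded energy into one explicit hypersurface whose weak
limit is smooth but not $s$-harmonic. The case $s=1$ shows that weak limits of
classical weakly harmonic maps need not be harmonic in any dimension $d\ge3$.
For symmetric targets we sharpen the known convergence result to a Lipschitz
estimate, and we show that arbitrarily small perturbations of such a target can
destroy weak compactness.
\end{abstract}

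\maketitle

\section{Introduction}\label{sec:intro}

Many existence and approximation results for variational problems with pointwise
constraints end with the same step. A sequence of exact or approximate critical
points is bounded in energy, and its weak limit has to be identified as a
critical point. The step is delicate because the Lagrange multiplier of the
constraint is bounded only in $L^1$.

We study this question for the Dirichlet energy of order $0<s\le1$,
\[
I[u]=\frac12\int |(-\Delta)^{\frac s2}u|^2\dd x,
\]
on maps from $\R^d$ into a closed smooth submanifold $\cM\subset\R^N$. Critical
points in a domain $\Om$ are the \emph{weakly $s$-harmonic maps}. For $s=1$ they
are the classical weakly harmonic maps, and their fractional theory goes back
to~\cite{DLR}. With the bilinear form $a$ of $(-\Delta)^s$ and the orthogonal
projection $P(p)$ onto $T_p\cM$, they solve
\begin{equation}\label{eq:el}
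a\big(u,P(u)\varphi\big)=0\qquad\text{for all }\varphi\in C_c^\infty(\Om;\R^N).
\end{equation}
We say that $\cM$ has the \emph{weak compactness property} if \eqref{eq:el}
passes to weak limits of solutions with bounded energy. Precise definitions are
given in section~\ref{sec:spaces}.

\subsection*{Symmetric targets}
If $\cM$ is a sphere, it suffices to test with $\phi Xu$, where $\phi$ is a
scalar function and $X$ is a skew-symmetric matrix. Antil, Bartels, and
Schikorra \cite[Theorem~3.4]{ABS} proved for $s<1$ that $a(u,\phi Xu)$ is weakly
continuous in $u$. This gives weak compactness for spheres and the convergence of
several finite element methods. The underlying conservation law is classical for
$s=1$, see \cite{Chen,Helein,ToroWang}, and was used for fractional problems with
homogeneous targets in \cite{SSW,MS}. In section~\ref{sec:compact} we record a
short proof of the quantitative statement
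\[
|a(f,\phi Xf)-a(g,\phi Xg)|\le C\,\|f-g\|_{L^2_s},
\]
valid for $0<s\le1$ on bounded subsets of the energy space, where $L^2_s$ is a
weighted $L^2$ space.

\subsection*{General targets}
Without symmetry, weak compactness is known in low dimensions. We refer to
\cite{Bethuel,FMS,Helein} for $(d,s)=(2,1)$ and to \cite{DLLR} for
$(d,s)=(1,\frac12)$. In higher dimensions, results are available under
additional assumptions on the maps such as stationarity, cf.~\cite{Lin} and, for
fractional maps into spheres, \cite{MPS}. For weak solutions and general targets
the problem is of long standing already for $s=1$ and $d\ge3$. It is the case
$p=2$ of \cite[Question~A]{Wang}, and to our knowledge it has remained open for
every pair $(d,s)$ with $d>2s$.

Our main result, Theorem~\ref{thm:main} with Corollary~\ref{cor:threshold},
settles all of these cases:
\[
\text{every closed $\cM$ has the weak compactness property}
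\quad\Longleftrightarrow\quad d\le 2s .
\]
A single target provides counterexamples for all $0<s\le1$ and $d>2s$, namely
\begin{equation}\label{eq:target}
\cM=\big\{(y,z)\in\R^3\times\R^6:\ (|y|-2)^2+(|z|-2)^2=1\big\}.
\end{equation}
We construct exact weak solutions $u_j$ on a fixed flat torus that are bounded in
energy and converge weakly to a real-analytic map which is not $s$-harmonic in
any open set. The same happens for a hypersurface diffeomorphic to $S^8$ and for
arbitrarily small perturbations of the product of spheres
$S^2\times S^5\times S^1$, although the product itself has the weak compactness
property. Thus the symmetry used in \cite{ABS} cannot be replaced by having the
topology of a sphere or by closeness to a symmetric target.

\subsection*{Forces exerted by defects}
Write a map into \eqref{eq:target} as $u=(\rho\om,\sigma v)$ with unit vectors
$\om$ and $v$. We force $\om$ to carry a lattice of small clusters of defects.
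They disappear in the weak limit, but their energy is weighted by $\rho^2$, so
they pull the map towards small values of $\rho$. This force survives and holds
the limit in a position where it is not harmonic. The scaling of the clusters is
the one that produces the strange term of Cioranescu and Murat \cite{CM} in
perforated domains. In our case there are no holes, and the equation is satisfied
across the defects.

The difficulty is to keep the defects alive. For $s=1$, prescribed point
singularities can be lost through concentration of energy on segments
\cite{BCL}, and a similar loss has to be excluded for $s=\frac12$. We use a
relaxed energy in the spirit of Bethuel, Brezis, and Coron \cite{BBC}; see also
\cite{HLP,Riviere}. The closest earlier work is that of Ziener \cite{Ziener}, who
obtained a nonconstant weakly harmonic map from a three-dimensional ball into
$S^2$ with constant trace. He showed that a half-turn symmetry can make the
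collapse to a constant more expensive than an explicit competitor.
Section~\ref{sec:relaxed} relies on this mechanism, and for $s=1$ our
Lemma~\ref{lem:slice} is a variant of \cite[Lemma~2.2]{Ziener}. The new elements
are a lower semicontinuous defect functional that is compatible with a lattice
and covers all $0<s\le1$, and the homogenization argument of
section~\ref{sec:failure}, which turns the energy gap into a failure of weak
compactness.

\subsection*{Outline}
Section~\ref{sec:spaces} fixes the notation. Section~\ref{sec:compact} contains
the positive results and is independent of what follows it. The relaxed energy is
constructed in section~\ref{sec:relaxed} and the counterexamples in
section~\ref{sec:failure}. Appendix~\ref{app:energy} estimates the energy of an
explicit comparison map.

\section{Fractional Sobolev spaces}\label{sec:spaces}

For $0<s<1$ let $K(h)=\frac12C_{d,s}|h|^{-d-2s}$, with $C_{d,s}$ chosen so that
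\[
(-\Delta)^sf(x)=2\,\mathrm{P.V.}\int_{\R^d}K(x-x')\big(f(x)-f(x')\big)\dd x'
\]
has the Fourier symbol $|k|^{2s}$. We set
\[
e(f,g)(x)=\int_{\R^d}K(x-x')\big(f(x)-f(x')\big)\cdot\big(g(x)-g(x')\big)\dd x'
\]
if $s<1$, and $e(f,g)=\nabla f\cdot\nabla g$ if $s=1$. In both cases we write
$e(f)=e(f,f)$ and
\[
E(f;S)=\int_S e(f)\dd x,\qquad a(f,g)=\int_{\R^d}e(f,g)\dd x .
\]
Let $\Om\subset\R^d$ be bounded and open. If $E(f;\Om)<\infty$ and
$g\in H^s(\R^d)$ has compact support in $\Om$, then $a(f,g)$ converges absolutely,
as a double integral if $s<1$, and $|a(f,g)|^2\le2E(f;\Om)E(g;\R^d)$.

\begin{definition}\label{def:wc}
A measurable map $u:\R^d\to\cM$ is \emph{weakly $s$-harmonic in $\Om$} if
$E(u;\Om)<\infty$ and \eqref{eq:el} holds. The target $\cM$ has the \emph{weak
compactness property for $(d,s)$} if the following is true for every bounded open
$\Om\subset\R^d$: whenever the maps $u_j$ are weakly $s$-harmonic in $\Om$,
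$\sup_jE(u_j;\Om)<\infty$, and $u_j\to u$ in $L^2_\loc(\R^d)$, the limit $u$ is
weakly $s$-harmonic in $\Om$.
\end{definition}

Let $\cT(\Om)$ denote the bounded functions in $H^s(\R^d)$ with compact support
in $\Om$. If $u$ is $\cM$-valued with $E(u;\Om)<\infty$ and $F$ is Lipschitz,
multiplication by $F(u)$ preserves $\cT(\Om)$. Moreover,
$F(u)\varphi_\eps\rightharpoonup F(u)\varphi$ in $H^s(\R^d)$ for the
mollifications $\varphi_\eps$ of $\varphi\in\cT(\Om)$. Hence \eqref{eq:el} extends
to all $\varphi\in\cT(\Om)$.

We use the standard embedding and trace theorems, cf.~\cite{DPV}. In particular,
let $2s<d$, let $Q$ be a bounded convex domain, and let $\bar f$ be the mean of
$f$ over the dilated set $LQ$. Then
\begin{equation}\label{eq:sobolev}
\|f-\bar f\|_{L^{2d/(d-2s)}(LQ)}^2\le C\,E(f;LQ),
\end{equation}
where, by scaling, $C$ does not depend on $L>0$.

If $s=\frac12$ and $f$ is bounded and periodic with a cell $Q$, let $U$ be its
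Poisson extension to $\R^{d+1}_+$. Expansion in Fourier series shows that
\begin{equation}\label{eq:extension}
E(f;Q)=\int_{Q\times(0,\infty)}|\nabla U|^2 ,
\end{equation}
and that $U$ minimizes the right-hand side among periodic extensions of $f$.

\section{Weak compactness for symmetric targets and low dimensions}
\label{sec:compact}

We start with the quantitative form of \cite[Theorem~3.4]{ABS}. Set
\[
\|f\|_{L^2_s}^2=\int_{\R^d}|f(x)|^2(1+|x|)^{-d-2s}\dd x .
\]

\begin{proposition}\label{prop:lipschitz}
Let $0<s\le1$, let $X\in\R^{N\times N}$ be skew-symmetric, and let
$\phi\in C_c^\infty(\Om)$. There is $C=C(d,s,\Om,X,\phi)$ such that for all
$f,g\in L^2_s$ with finite energy in $\Om$,
\[
|a(f,\phi Xf)-a(g,\phi Xg)|
\le C\big(\|f+g\|_{L^2_s}+E(f+g;\Om)^{\frac12}\big)\|f-g\|_{L^2_s}.
\]
\end{proposition}

\begin{proof}
Put $p=f+g$ and $h=X(f-g)$. Since $X$ is skew-symmetric, twice the difference to
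be estimated equals $a(p,\phi h)-a(\phi p,h)$. We claim that
\begin{equation}\label{eq:commutator}
a(p,\phi h)-a(\phi p,h)=\int_{\R^d}h\cdot\big(2e(\phi,p)-p\,(-\Delta)^s\phi\big)\dd x,
\end{equation}
with $e(\phi,p)$ taken componentwise. For $s=1$ this is an integration by parts.
For $s<1$ the integrand of the double integral on the left is
\[
K(x-x')\big(\phi(x)-\phi(x')\big)\big(p(x)\cdot h(x')-p(x')\cdot h(x)\big).
\]
Restrict to $|x-x'|>\eps$, exchange $x$ and $x'$ in the first product, and write
$p(x')=p(x)-(p(x)-p(x'))$. This gives \eqref{eq:commutator} for the truncated
kernel. The following bounds also hold for the truncated kernels, uniformly in
$\eps$. We have $|(-\Delta)^s\phi|\le C(1+|x|)^{-d-2s}$ in $\R^d$ and
$|e(\phi,p)|\le Ce(p)^{1/2}$ in $\Om$. Outside $\Om$,
\[
|e(\phi,p)(x)|\le C(1+|x|)^{-d-2s}\big(|p(x)|+\|p\|_{L^2(\Om)}\big).
\]
Dominated convergence yields \eqref{eq:commutator}, and the Cauchy--Schwarz
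inequality gives the assertion.
\end{proof}

Weak convergence in $H^s(\R^d)$ implies strong convergence in $L^2_s$, and the
test functions $u\times\phi$ of \cite{ABS} are finite sums of terms $\phi Xu$. The
proposition therefore contains the limit passage proved there, with a rate. The
next statement is essentially known from the works quoted in the introduction. We
include a proof to complete the picture.

\begin{theorem}[Weak compactness]\label{thm:positive}
Let $0<s\le1$. The target $\cM$ has the weak compactness property for $(d,s)$ if
\textup{(a)} $\cM$ is an orbit of a closed subgroup of $O(N)$, or if
\textup{(b)} $d\le2s$.
\end{theorem}

\begin{proof}
Let $u_j$ and $u$ be as in Definition~\ref{def:wc}. Then $E(u;\Om)<\infty$,
$u_j\to u$ in $L^2_s$, and $a(u_j,\psi)\to a(u,\psi)$ for $\psi\in\cT(\Om)$.

\emph{Proof of (a).} Let $X_1,\dots,X_k$ span the Lie algebra of the group. The
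vectors $X_ip$ span $T_p\cM$, so there are smooth maps $Y_i$ with
$P(p)\varphi=\sum_i(Y_i(p)\cdot\varphi)X_ip$. By
Proposition~\ref{prop:lipschitz}, the identity $a(u_j,\phi X_iu_j)=0$ passes to
$u$. It extends to $\phi\in\cT(\Om)$, and the choices $\phi=Y_i(u)\cdot\varphi$
give \eqref{eq:el}.

\emph{Proof of (b).} A subsequence converges locally uniformly outside a finite
set $\Sigma\subset\Om$. If $d<2s$, this holds with $\Sigma=\emptyset$ by Morrey's
embedding. If $d=2s$, we use the small energy regularity theorem: there is
$\eps_0(\cM)>0$ such that the weakly $s$-harmonic maps in a ball $B$ with
$E(\,\cdot\,;B)\le\eps_0$ are equicontinuous in a smaller concentric ball. See
\cite{Helein,SU} for $s=1$. For $s=\frac12$ it is the free boundary regularity
theorem of \cite{Scheven,JLZ} applied to the Poisson extension. We take for
$\Sigma$ the atoms of mass at least $\eps_0$ of a weak limit of $e(u_j)\dd x$.

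For $p,p'\in\cM$ we have $|(I-P(p))(p-p')|\le C|p-p'|^2$. This inequality, or its
infinitesimal version if $s=1$, gives
$|a(u_j,\psi)|\le C\|\psi\|_{L^\infty}E(u_j;\Om)$ for all $\psi\in\cT(\Om)$ that
are normal to $\cM$ along $u_j$. For $\varphi\in C_c^\infty(\Om\setminus\Sigma;\R^N)$
it follows that
\[
a\big(u_j,P(u)\varphi\big)=a\big(u_j,(I-P(u_j))P(u)\varphi\big)\to0 .
\]
So $u$ solves \eqref{eq:el} in $\Om\setminus\Sigma$. For $d=2s$ points have zero
$H^s$-capacity, and a cutoff argument removes $\Sigma$.
\end{proof}

\section{A relaxed energy for symmetric defects}\label{sec:relaxed}

From now on we work in the lowest dimension that exceeds $2s$,
\[
n=\lfloor2s\rfloor+1\in\{1,2,3\}.
\]
We fix a lattice $\Lambda\subset\R^n$, a finite group $D\subset O(n)$ preserving
it, and a union of segments $\Gamma$. Polar coordinates in the $(x_1,x_2)$-plane
are denoted by $(r,\theta)$.
\begin{itemize}
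\item For $n=1$ let $\Lambda=\Z$, $D=\{\pm1\}$, and $\Gamma=\{0<|x|<2\}$.
\item For $n=2$ let $\Lambda$ be generated by $(1,0)$ and
$(\frac12,\frac{\sqrt3}2)$. Let $D$ be generated by the reflections in the lines
$\theta\in\frac\pi6\Z$, and let $\Gamma=\{0<r<2,\ \theta\in\frac\pi6\Z\}$, which
consists of twelve segments.
\item For $n=3$ take $\Lambda\times\Z$, $D\times\{\pm1\}$, and
$\Gamma\times\{0\}$ with the planar objects just defined.
\end{itemize}
The Voronoi cell $Q$ of $\Lambda$ is convex and $D$-invariant, and $Q_L=LQ$
contains the ball $B_{L/2}$. We always assume $L\ge6$ and write
$E_L(f)=E(f;Q_L)$.

An element $A\in D$ acts on vectors $\om=(\om_0,\dots,\om_{n-1})$ by a diagonal
matrix $\iota_A$. It fixes $\om_0$, multiplies $\om_1$ by the determinant of the
planar part of $A$ if $n\ge2$, and multiplies $\om_2$ by $A_{33}$ if $n=3$. The
only unit vectors fixed by all $\iota_A$ are $\pm p_0=\pm(1,0,\dots,0)$. We define
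\[
\cS_L=\big\{\om:\R^n\to S^{n-1}:\ \om\text{ is $L\Lambda$-periodic},\
\om\circ A=\iota_A\om\text{ for }A\in D,\ E_L(\om)<\infty\big\}.
\]
Formally, the symmetry forces $\om=\pm p_0$ on $\Gamma$. The functional in the
next proposition penalizes deviations from a prescribed pattern of signs.

\begin{proposition}\label{prop:relaxed}
There is a functional $\cP:\bigcup_L\cS_L\to[0,\infty)$ with the following
properties.
\begin{enumerate}
\item[(i)] If $\|\om-\om'\|_{L^\infty}<2$, then $\cP(\om)=\cP(\om')$.
\item[(ii)] If $\om_i\in\cS_{L_i}$ with $L_i\ge L$, $\om\in\cS_L$, and
$\om_i\to\om$ almost everywhere, then
\[
E_L(\om)+\cP(\om)\le\liminf_{i\to\infty}\big(E_{L_i}(\om_i)+\cP(\om_i)\big).
\]
\item[(iii)] There are constants $L_0$ and $E_*<\cP(p_0)=\cP(-p_0)$ such that for
every $L\ge L_0$ some $\om_L\in\cS_L$ satisfies $E_L(\om_L)+\cP(\om_L)\le E_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
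In each case we define a sign function $\chi_\om:\Gamma\to\{\pm1\}$ and a constant
$\lambda>0$, and we set
\[
\cP(\om)=\lambda\int_\Gamma|\chi_\om-\chi_0|\dd\cH^1,\qquad
\chi_0(\xi)=\operatorname{sign}(|\xi|-1).
\]
It will be clear that $\chi_\om=\om_0$ at points of $\Gamma$ near which $\om$ is
continuous, and that
$\|\chi_\om-\chi_{\om'}\|_{L^\infty}\le\|\om-\om'\|_{L^\infty}$. The second fact
implies (i). The first gives $\cP(\pm p_0)=\lambda\cH^1(\Gamma)$, which equals
$24\lambda$ if $n\ge2$.

\emph{The comparison maps.} Let $b(\theta)=\frac1{24}\arcsin(\sin6\theta)$. This
is a zigzag function with slopes $\pm\frac14$ that is odd about every point of
$\frac\pi6\Z$. For $R\ge2$ let $\zeta$ be a smooth radial cutoff function with
$0\le\zeta\le1$, $\zeta=1$ in $B_R$, $\zeta=0$ outside $B_{2R}$, and
$|\nabla\zeta|\le C/R$. On $\R^3$ we define
\begin{equation}\label{eq:competitor}
\om^*=\frac{\Phi}{|\Phi|},\qquad
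\Phi(x)=\Big(\frac{|x|^2-1}2,\ \zeta\,r\,b(\theta),\ \zeta\,x_3\Big).
\end{equation}
The field $\Phi$ is locally Lipschitz and equivariant. It vanishes only at the
twelve points with $r=1$, $x_3=0$, $\theta\in\frac\pi6\Z$, and near them $|\Phi|$
is comparable to the distance from these points. Hence $|\nabla\om^*|$ is bounded
by a multiple of the inverse distance. Also, $\om^*=p_0$ outside $B_{2R}$. By
Lemma~\ref{lem:energy} in the appendix, we can fix $R$ such that
\begin{equation}\label{eq:gap}
\int_{\R^3}|\nabla\om^*|^2<21\pi^2,\qquad
\int_{\R^3_+}\big(|\nabla\om^*_0|^2+|\nabla\om^*_1|^2\big)<60 .
\end{equation}
The restriction of $\om^*$ to $\R^n\times\{0\}$ has values in
$S^{n-1}\times\{0\}$. For $L\ge L_0=4R+4$ let $\om_L$ be the periodic extension of
this restriction from $Q_L$. We show below that $E_L(\om_L)$ is finite. Since
$\om_L=\chi_0p_0$ on $\Gamma$, we then have $\om_L\in\cS_L$ and $\cP(\om_L)=0$.

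\emph{The case $s\notin\{\frac12,1\}$.} If $s<\frac12$, then $n=1$, and we put
$\chi_\om=\om|_\Gamma$. If $\frac12<s<1$, then $n=2$, and $\om$ has a trace on
$\Gamma$. The trace has unit length, and its component $\om_1$ vanishes by
symmetry. We let $\chi_\om$ be the trace of $\om_0$. In both cases the map
$\om\mapsto\chi_\om$ is continuous from the weak topology of $H^s(B_3)$ to
$L^1(\Gamma)$. Together with Fatou's lemma this proves (ii) for every $\lambda$.

The restriction of $\om^*$ has bounded variation if $n=1$, and it has a gradient
in $L^p(\R^2)$ for all $p<2$ if $n=2$. Thus, for some $p>2s$ and a constant
independent of $L$,
\[
\int_{Q_L}|\om_L(x+h)-\om_L(x)|^2\dd x\le C\min\{|h|^p,1\}.
\]
So $E_*=\sup_LE_L(\om_L)$ is finite, and (iii) holds if $\lambda$ is large.

\emph{The case $s\in\{\frac12,1\}$.} For $s=1$ let $U=\om$ and $Z_L=Q_L$. For
$s=\frac12$ let $U$ be the Poisson extension of $\om$ and
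$Z_L=Q_L\times(0,\infty)$. In both cases $U$ is defined in three dimensions,
$|U|\le1$, and $E_L(\om)=\int_{Z_L}|\nabla U|^2$. For $\xi\in\Gamma$ and
$0<\eps<1$, let $\Delta_\eps(\xi)$ be the disc ($s=1$) or upper half-disc
($s=\frac12$) of radius $\eps$ that is centered at $\xi$ and orthogonal to
$\Gamma$. Let $m_\eps(\xi)$ be the mean of $U_0$ over the circular part of its
boundary.

Lemma~\ref{lem:slice} below shows that $\chi_\om=\lim_{\eps\to0}m_\eps$ exists and
lies in $\{\pm1\}$ almost everywhere on $\Gamma$. It also provides an odd,
increasing, Lipschitz function $\Psi$ on $[-1,1]$ with
\begin{equation}\label{eq:slice}
|\Psi(\chi_\om(\xi))-\Psi(m_\eps(\xi))|\le\int_{\Delta_\eps(\xi)}|\nabla U|^2\dd\cH^2 .
\end{equation}
We choose $\lambda=\Psi(1)$, so that
$\cP(\om)=\int_\Gamma|\Psi(\chi_\om)-\Psi(\chi_0)|$. By the lemma,
$\cP(\pm p_0)=24\pi^2$ for $s=1$ and $\cP(\pm p_0)>60$ for $s=\frac12$. Now (iii)
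follows from \eqref{eq:gap}. For $s=\frac12$ we use here \eqref{eq:extension} and
the fact that the periodic extension of $(\om_0^*,\om_1^*)$ from $Z_L$ has the
trace $\om_L$.

To prove (ii), we pass to a subsequence that realizes the limit inferior and may
assume that its energies are bounded. The corresponding maps $U_i$ converge to $U$
weakly in $H^1$ on bounded subsets of $Z_L$. Fix $0<\nu<1$ and $0<\eps<\nu/4$, and
put $\Gamma_\nu=\Gamma\cap\{|\xi|>\nu\}$. Since $\tan\frac\pi{12}>\frac14$, the
sets $\Delta_\eps(\xi)$ with $\xi\in\Gamma_\nu$ are pairwise disjoint. Their union
$T_\eps\subset Z_L$ consists of twelve cylinders or half-cylinders. By the
compactness of the trace on their lateral surfaces, the means $m^i_\eps$ of $U_i$
converge to $m_\eps$ in $L^1(\Gamma_\nu)$. Applying \eqref{eq:slice} first to $U$
and then to $U_i$, we find
\begin{align*}
\int_{\Gamma_\nu}|\Psi(\chi_\om)-\Psi(\chi_0)|
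&\le\int_{T_\eps}|\nabla U|^2
 +\lim_{i\to\infty}\int_{\Gamma_\nu}|\Psi(m^i_\eps)-\Psi(\chi_0)|\\
&\le\int_{T_\eps}|\nabla U|^2
 +\liminf_{i\to\infty}\Big(\cP(\om_i)+\int_{T_\eps}|\nabla U_i|^2\Big).
\end{align*}
We add the inequality
$\int_{Z_L\setminus T_\eps}|\nabla U|^2\le\liminf_i\int_{Z_L\setminus T_\eps}|\nabla U_i|^2$
and use $Z_L\subset Z_{L_i}$. Letting first $\eps\to0$ and then $\nu\to0$
gives~(ii).
\end{proof}

It remains to prove the estimate on slices. It follows from the familiar argument
for one-dimensional phase transitions, cf.~\cite{Modica}, in a logarithmic radial
variable.

\begin{lemma}\label{lem:slice}
Let $s\in\{\frac12,1\}$. There is an odd, strictly increasing, Lipschitz function
$\Psi$ on $[-1,1]$, with $\Psi(1)=\pi^2$ for $s=1$ and $\Psi(1)>\frac52$ for
$s=\frac12$, such that the following holds. For every $\om\in\cS_L$ and almost
every $\xi\in\Gamma$, the limit $\chi_\om(\xi)=\lim_{\eps\to0}m_\eps(\xi)$ exists,
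belongs to $\{\pm1\}$, and satisfies \eqref{eq:slice}.
\end{lemma}

\begin{proof}
For almost every $\xi$, the restriction of $U$ to $\Delta_1(\xi)$ belongs to $H^1$
and inherits the symmetry. It has unit length on the disc if $s=1$, and on the
flat part of the boundary if $s=\frac12$. Use polar coordinates
$(\exp\tau,\vartheta)$ around $\xi$ with $0<\vartheta<\alpha$, where $\alpha=2\pi$
for $s=1$ and $\alpha=\pi$ for $s=\frac12$. Write $m(\tau)$ for the mean of
$U_0(\tau,\cdot)$. We claim that, for almost every $\tau$,
\begin{equation}\label{eq:W}
\int_0^\alpha|\partial_\vartheta U|^2\dd\vartheta\ge W(m(\tau)),
\end{equation}
with an even continuous function $W\ge0$ on $[-1,1]$ that vanishes only at $\pm1$.

\emph{Estimate for $s=1$.} The half-turn about the line through $0$ and $\xi$
belongs to $D$ and changes the signs of $U_1$ and $U_2$. The mean of $U$ on the
circle is therefore $mp_0$. Wirtinger's inequality gives \eqref{eq:W} with
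$W(m)=2\pi(1-m^2)$.

\emph{Estimate for $s=\frac12$.} The function $U_0$ is even and $U_1$ is odd about
$\vartheta=\frac\pi2$. Let $(f_0,f_1)=U(\tau,0)\in S^1$. Then
\[
f_1=-\int_0^{\pi/2}\partial_\vartheta U_1\dd\vartheta,\qquad
m-f_0=\int_0^{\pi/2}\Big(1-\frac{2\vartheta}\pi\Big)\partial_\vartheta U_0\dd\vartheta .
\]
By the Cauchy--Schwarz inequality,
\[
\int_0^\pi|\partial_\vartheta U|^2\dd\vartheta
\ge\frac4\pi\big(1-f_0^2+3(f_0-m)^2\big).
\]
Minimizing over $|f_0|\le1$ gives \eqref{eq:W} with
\[
W(m)=\frac4\pi
\begin{cases}1-\frac32m^2,&|m|\le\frac23,\\[2pt] 3(1-|m|)^2,&\frac23\le|m|\le1.\end{cases}
\]

In both cases we set $\Psi(m)=2\int_0^m\sqrt{\alpha W}$. Since
$\int_0^\alpha|\partial_\tau U|^2\dd\vartheta\ge\alpha|m'|^2$, we obtain
\[
\int_{\Delta_\eps(\xi)}|\nabla U|^2\dd\cH^2
\ge\int_{-\infty}^{\log\eps}\big(\alpha|m'|^2+W(m)\big)\dd\tau
\ge\int_{-\infty}^{\log\eps}|(\Psi\circ m)'|\dd\tau .
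\]
Thus $\Psi\circ m$, and with it $m$, has a limit as $\tau\to-\infty$, and
\eqref{eq:slice} holds. The limit is $\pm1$ because $W(m)$ is integrable. For
$s=1$ we have $\Psi(1)=4\pi\int_0^1\sqrt{1-m^2}\dd m=\pi^2$. For $s=\frac12$ we
use $1-\frac32m^2\ge(1-m^2)^2$ on $[0,\frac23]$ to get
\[
\Psi(1)\ge4\Big(\frac{46}{81}+\frac{\sqrt3}{18}\Big)>\frac52 .\qedhere
\]
\end{proof}

\section{Failure of weak compactness}\label{sec:failure}

Let $\ell\ge0$ and let $\cC\subset(0,\infty)^2\times\R^\ell$ be a smooth closed
embedded curve, whose points we write as $\gamma=(\rho,\sigma,w)$. We assume that
\begin{equation}\label{eq:hyp}
\text{no minimum point of $\rho|_\cC$ is a critical point of $\sigma|_\cC$,}
\end{equation}
and we consider the closed manifold
\[
\cM_\cC=\big\{(\rho\om,\sigma v,w):\ (\rho,\sigma,w)\in\cC,\ \om\in S^2,\ v\in S^5\big\}
\subset\R^{9+\ell}.
\]
After a dilation we may assume that $\min_\cC\rho=1$. We fix a point
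$(1,\sigma_*,w_*)\in\cC$. By \eqref{eq:hyp} and compactness there is $\rho_1>1$
such that $\sigma|_\cC$ has no critical point in $\{\rho\le\rho_1\}$.

\subsection{Equivariant minimizers}
Let $\Xi=\{\pm2\pi\}$ if $n=1$. If $n\ge2$, let $\Xi$ consist of the six vectors
of length $4\pi/\sqrt3$ in the $(x_1,x_2)$-plane with
$\theta\in\frac\pi6+\frac\pi3\Z$. The set $\Xi$ is $D$-invariant, its elements
have a common length $\kappa$, and $k\cdot c\in2\pi\Z$ for $k\in\Xi$ and
$c\in\Lambda$. The real Euclidean space
\[
V=\{z\in\mathbb{C}^\Xi:\ z_{-k}=\overline{z_k}\}
\]
has dimension $2$ or $6$. We identify $\R^n\times V\times\R^\ell$ with a subspace
of $\R^3\times\R^6\times\R^\ell$ and let $\cM'$ be its intersection with
$\cM_\cC$. In the next two propositions the target is $\cM'$.

Given $\delta>0$ and $j\in\mathbb{N}$, we define $L=L_j$ by
\begin{equation}\label{eq:scaling}
L^{n-2s}=\delta j^{2s}.
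\end{equation}
Since $n>2s$, we have $L_j\to\infty$, and we only consider $j$ with $L_j\ge L_0$.
Let $G$ be the group of isometries $g(x)=Ax+c$ with $A\in D$ and $c\in L\Lambda$.
It has the orthogonal representation
\[
\pi_g(y,z,w)=\Big(\iota_Ay,\ \big(\exp(\ii k\cdot c/(jL))\,z_{A^{-1}k}\big)_{k\in\Xi},\ w\Big)
\]
on $\R^n\times V\times\R^\ell$, which preserves $\cM'$. Our admissible set is
\[
\cA_j=\big\{u:\R^n\to\cM':\ u\circ g=\pi_gu\text{ for all }g\in G,\ E_L(u)<\infty\big\}.
\]
For $u=(\rho\om,\sigma v,w)\in\cA_j$ the energy density $e(u)$ is $G$-invariant,
$\gamma=(\rho,\sigma,w)$ is $L\Lambda$-periodic, and $\om\in\cS_L$. We minimize
\[
F(u)=E_L(u)+\cP(\om).
\]
Because $\om$ and $v$ have unit length, $|u(x)-u(x')|^2$ equals
\[
|\gamma(x)-\gamma(x')|^2+\rho(x)\rho(x')|\om(x)-\om(x')|^2
+\sigma(x)\sigma(x')|v(x)-v(x')|^2 .
\]
This gives the decomposition
\begin{equation}\label{eq:split}
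\begin{gathered}
F(u)=E_L(\om)+\cP(\om)+\cR(u),\\
\cR(u)=E_L(\gamma)+E_L^{\rho\rho-1}(\om)+E_L^{\sigma\sigma}(v).
\end{gathered}
\end{equation}
The superscripts mean that the weights $\rho(x)\rho(x')-1$ and
$\sigma(x)\sigma(x')$ are inserted into the double integrals. For $s=1$ the
weights are $\rho^2-1$ and $\sigma^2$. All terms in \eqref{eq:split} are
nonnegative. The terms of $\cR$, also when taken over any fixed bounded set in
place of $Q_L$, are lower semicontinuous under almost everywhere convergence with
locally bounded energy. For $s<1$ this is Fatou's lemma. For $s=1$ it follows from
the weak convergence of $\nabla\gamma$, $\sqrt{\rho^2-1}\,\nabla\om$, and
$\sigma\nabla v$.

\begin{proposition}\label{prop:min}
The functional $F$ has a minimizer in $\cA_j$. Every minimizer is weakly
$s$-harmonic in every bounded open subset of $\R^n$. With
$C_0=\sigma_*^2|Q|\kappa^{2s}$ it satisfies
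\begin{equation}\label{eq:bounds}
\cR(u)\le C_0\delta,\qquad F(u)\le E_*+C_0\delta .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Existence and bounds.} The map
\[
v_*(x)=|\Xi|^{-1/2}\big(\exp(\ii k\cdot x/(jL))\big)_{k\in\Xi}
\]
has unit length and is equivariant. It is an eigenfunction of $(-\Delta)^s$, and
$e(v_*)=v_*\cdot(-\Delta)^sv_*=(\kappa/(jL))^{2s}$. By \eqref{eq:scaling} we have
$E_L(v_*)=|Q|\kappa^{2s}\delta$. For every $\om'\in\cS_L$, the map
$(\om',\sigma_*v_*,w_*)$ thus belongs to $\cA_j$, and
\begin{equation}\label{eq:compare}
F(\om',\sigma_*v_*,w_*)=E_L(\om')+\cP(\om')+C_0\delta .
\end{equation}
In particular $\cA_j$ is not empty. A minimizing sequence is bounded in
$H^s_\loc$, so a subsequence converges almost everywhere to a map $u\in\cA_j$. By
\eqref{eq:split} and Proposition~\ref{prop:relaxed}(ii), this map is a minimizer.
For any minimizer, comparison with \eqref{eq:compare} for $\om'=\om$ gives the
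first bound in \eqref{eq:bounds}. The choice $\om'=\om_L$ gives the second.

\emph{The Euler--Lagrange equation.} We use symmetric criticality,
cf.~\cite{Palais}. Let $\varphi$ be a smooth test function with compact support.
The locally finite sum
\[
\widetilde\varphi=\sum_{g\in G}\pi_g^{-1}\varphi\circ g
\]
is smooth and equivariant, and it is bounded together with its derivatives. Let
$\Pi$ be the nearest point projection onto $\cM'$, which commutes with all
$\pi_g$. For small $|t|$ the map $u_t=\Pi(u+t\widetilde\varphi)$ belongs to
$\cA_j$ and is uniformly close to $u$. By Proposition~\ref{prop:relaxed}(i), the
term $\cP$ does not depend on $t$. Moreover,
$u_t=u+tP(u)\widetilde\varphi+t^2h_t$, where $h_t$ is a function of
$(u,\widetilde\varphi)$ with a Lipschitz constant independent of $t$. Hence
$E_L(h_t)$ is bounded, and minimality yields
\[
0=\int_{Q_L}e\big(u,P(u)\widetilde\varphi\big)\dd x
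=\sum_{g\in G}\int_{gQ_L}e\big(u,P(u)\varphi\big)\dd x
=|D|\,a\big(u,P(u)\varphi\big).
\]
The second equality uses $u\circ g=\pi_gu$ and $P(\pi_gp)=\pi_gP(p)\pi_g^{-1}$.
The third holds because the cells $gQ_L$ cover almost every point exactly $|D|$
times. The rearrangements are justified by the absolute convergence of
$a(u,P(u)\varphi)$.
\end{proof}

\subsection{The effect of the defects}
The energy gap of Proposition~\ref{prop:relaxed} now keeps the minimizers close
to the minimum of $\rho$ on average.

\begin{proposition}\label{prop:pin}
There are $\delta>0$ and $j_0$ such that, for all $j\ge j_0$ and every minimizer
of $F$ in $\cA_j$, the mean $\bar\rho$ of $\rho$ over $Q_{L_j}$ satisfies
$\bar\rho\le\rho_1$.
\end{proposition}

\begin{proof}
Otherwise there are $\delta_i\to0$, indices $j_i$ whose associated lengths satisfy
$L_i\to\infty$, and minimizers $u_i$ with $\bar\rho_i>\rho_1$. Passing to a
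subsequence, $\bar\rho_i\to\rho_\infty\ge\rho_1>1$. By \eqref{eq:sobolev} and
\eqref{eq:bounds},
\[
\|\rho_i-\bar\rho_i\|^2_{L^{2n/(n-2s)}(Q_{L_i})}\le C\,\cR(u_i)\le CC_0\delta_i\to0 .
\]
The energies $E_{L_i}(\om_i)$ are bounded, and the cells $Q_{L_i}$ exhaust $\R^n$.
For a further subsequence, $\rho_i\to\rho_\infty$ and $\om_i\to\om$ almost
everywhere in $\R^n$. Lower semicontinuity gives, for every ball $B$,
\[
(\rho_\infty^2-1)\,E(\om;B)\le\liminf_{i\to\infty}\cR(u_i)=0 .
\]
So $\om$ is constant, and by equivariance $\om=\pm p_0$.
Proposition~\ref{prop:relaxed}(ii) and \eqref{eq:bounds} imply
\[
\cP(\pm p_0)\le\liminf_{i\to\infty}\big(E_{L_i}(\om_i)+\cP(\om_i)\big)\le E_* ,
\]
which contradicts Proposition~\ref{prop:relaxed}(iii).
\end{proof}

A rescaling of the minimizers now leads to our main result.

\begin{theorem}[Failure of weak compactness]\label{thm:main}
Let $\cC$ satisfy \eqref{eq:hyp}, let $0<s\le1$, and let $d>2s$. There are maps
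$u_j:\R^d\to\cM_\cC$, periodic with respect to a common lattice, such that:
\begin{enumerate}
\item[(i)] each $u_j$ is weakly $s$-harmonic in every bounded open set $\Om$, and
$\sup_jE(u_j;\Om)<\infty$;
\item[(ii)] $u_j\to u$ strongly in $L^2_\loc(\R^d)$ and weakly in
$H^s_\loc(\R^d)$;
\item[(iii)] the limit $u:\R^d\to\cM_\cC$ is real-analytic and is not weakly
$s$-harmonic in any nonempty open set.
\end{enumerate}
\end{theorem}

\begin{proof}
We first treat the dimension $n$ and the target $\cM'$. Fix $\delta$ as in
Proposition~\ref{prop:pin}. For $j\ge j_0$ choose a minimizer
$\widehat u_j\in\cA_j$ and set
\[
u_j(x)=\widehat u_j(jL_jx).
\]
These maps are weakly $s$-harmonic by Proposition~\ref{prop:min}. For $c\in\R^n$
let $T_c$ be the orthogonal map that multiplies $z_k$ by $\exp(\ii k\cdot c)$ and
fixes $y$ and $w$. Equivariance gives
\begin{equation}\label{eq:translate}
u_j(x+c)=T_cu_j(x)\qquad\text{for }c\in j^{-1}\Lambda .
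\end{equation}
Since $T_c$ is the identity for $c\in\Lambda$, all $u_j$ are $\Lambda$-periodic.
The density $e(u_j)$ is $j^{-1}\Lambda$-periodic. By \eqref{eq:scaling} and
\eqref{eq:bounds}, its mean value is
\[
\frac{(jL_j)^{2s}}{|Q|L_j^n}\,E_{L_j}(\widehat u_j)
=\frac{E_{L_j}(\widehat u_j)}{|Q|\delta}\le\frac{E_*+C_0\delta}{|Q|\delta}.
\]
This proves (i), and (ii) holds for a subsequence.

\emph{Identification of the limit.} Every $c\in\R^n$ is a limit of points
$c_j\in j^{-1}\Lambda$. So \eqref{eq:translate} implies $u(\cdot+c)=T_cu$ for all
$c$, that is, $T_{-x}u(x)$ is constant. Hence
\[
u(x)=(\rho\om,\sigma v(x),w),\qquad v(x)=\big(\exp(\ii k\cdot x)z_k\big)_{k\in\Xi},
\]
with a constant point $(\rho,\sigma,w)\in\cC$ and constant unit vectors $\om$ and
$z$. The number $\rho$ is the limit of the means in Proposition~\ref{prop:pin}, so
$\rho\le\rho_1$. A unit tangent $(\dot\rho,\dot\sigma,\dot w)$ of $\cC$ at this
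point therefore has $\dot\sigma\ne0$. For $\phi\in C_c^\infty(\R^n)$ the field
$\psi=\phi\,(\dot\rho\om,\dot\sigma v,\dot w)$ is smooth and tangential along $u$.
Since $(-\Delta)^su=\kappa^{2s}(0,\sigma v,0)$, we obtain
\[
a(u,\psi)=\kappa^{2s}\sigma\dot\sigma\int_{\R^n}\phi\dd x .
\]
This does not vanish if $\int\phi\ne0$, which proves (iii).

\emph{The full target and higher dimensions.} At a point of $\cM'$, the tangent
space of $\cM_\cC$ is the sum of the tangent space of $\cM'$ and the orthogonal
complement of $\R^n\times V\times\R^\ell$. The maps $u_j$ and $u$ have no
component in this complement. So \eqref{eq:el} for $\cM'$ and for $\cM_\cC$ are
equivalent for these maps.

Finally, $d>2s$ means $d\ge n$. We extend $u_j$ and $u$ to $\R^d$ so that they do
not depend on the last $d-n$ variables. Integrating the kernel $K$ of $\R^d$ over
these variables gives the kernel of $\R^n$. Hence the energy densities are
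unchanged, and $a(u_j,P(u_j)\varphi)$ equals the corresponding expression on
$\R^n$ with $\varphi$ replaced by its integral over the additional variables. The
same holds for $u$, and for $s=1$ it is immediate. Thus (i)--(iii) persist.
\end{proof}

\begin{corollary}\label{cor:threshold}
Let $0<s\le1$ and $d\ge1$. Every closed target has the weak compactness property
for $(d,s)$ if and only if $d\le2s$. Each of the following targets fails to have
it for all pairs $(d,s)$ with $d>2s$:
\begin{enumerate}
\item[(a)] the hypersurface \eqref{eq:target};
\item[(b)] for every $0<\mu<1$, the manifold
\[
\big\{\big((1+\mu w_1)\om,(1+\mu w_2)v,w\big):\ \om\in S^2,\ v\in S^5,\ w\in S^1\big\}
\subset\R^{11},
\]
which for $\mu=0$ has the property for all $(d,s)$;
\item[(c)] a smooth hypersurface of $\R^9$ that is diffeomorphic to $S^8$.
\end{enumerate}
\end{corollary}

\begin{proof}
The targets (a) and (b) are of the form $\cM_\cC$. In (a) the minimum of $\rho$ is
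attained only at $(\rho,\sigma)=(1,2)$, and in (b) only at $w=(-1,0)$. At these
points $\dot\sigma\ne0$, so Theorem~\ref{thm:main} applies. The positive
statements follow from Theorem~\ref{thm:positive}.

For (c) we return to the circle $\cC$ of (a). The folding map
\[
(\rho,\sigma)\mapsto(2-|\rho-2|,\,2-|\sigma-2|)
\]
is $1$-Lipschitz, maps $\cC$ onto the arc $\cC_0=\cC\cap\{\rho\le2,\sigma\le2\}$,
and increases neither $\rho$ nor $\sigma$. By \eqref{eq:split}, applying it to
$\gamma$ does not increase $F$. We may therefore choose the minimizers, and hence
their limit, with $\gamma\in\cC_0$. Extend a slightly larger arc of $\cC$ to a
smooth embedded arc in the quadrant that joins the two positive half-axes and is
a segment orthogonal to them near its ends. The set of all $(y,z)$ with
$(|y|,|z|)$ on this arc is a smooth hypersurface diffeomorphic to $S^8$. It
coincides with \eqref{eq:target} near the values of $u_j$ and $u$, so (i)--(iii)
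of Theorem~\ref{thm:main} hold for it as well.
\end{proof}

\begin{remark}
The maps $u_j$ solve \eqref{eq:el} exactly. For general targets and $d>2s$, a
convergence proof for an approximation scheme thus cannot rest on an energy bound
and a vanishing residual alone. There is no conflict with the compactness theory
for stationary maps \cite{Lin}, since $\cP$ is not invariant under variations of
the domain. We have not characterized the individual targets with the weak
compactness property, and our examples are periodic rather than solutions with a
common exterior datum.
\end{remark}

\appendix

\section{Energy of the comparison map}\label{app:energy}

\begin{lemma}\label{lem:energy}
If $R$ is sufficiently large, the map \eqref{eq:competitor} satisfies
\eqref{eq:gap}.
\end{lemma}

\begin{proof}
Outside $B_R$ we have $|\nabla\om^*|\le C|x|^{-2}$ with $C$ independent of $R$.
The cutoff therefore increases the integrals by at most $C/R$, and it suffices to
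prove the strict inequalities for $\zeta\equiv1$.

We use toroidal coordinates $\eta>0$, $\psi\in(-\pi,\pi)$, and $\theta$. With
$h=\cosh\eta-\cos\psi$ they are given by
\[
r=\frac{\sinh\eta}h,\qquad x_3=\frac{\sin\psi}h,\qquad
\frac{|x|^2-1}2=\frac{\cos\psi}h .
\]
The Euclidean metric is
$h^{-2}(\mathrm{d}\eta^2+\mathrm{d}\psi^2+\sinh^2\!\eta\,\mathrm{d}\theta^2)$, so
\[
|\nabla f|^2\dd x=r\Big(|f_\eta|^2+|f_\psi|^2+\frac{|f_\theta|^2}{\sinh^2\eta}\Big)
\dd\eta\dd\psi\dd\theta .
\]
The half-space $\R^3_+$ corresponds to $0<\psi<\pi$. The expansion
$r=1+2\sum_{k\ge1}\exp(-k\eta)\cos k\psi$ gives
\begin{equation}\label{eq:poisson}
\int_0^\pi r\dd\psi=\pi,\qquad
\int_0^\pi r\sin^2\psi\dd\psi=\frac\pi2\big(1-\exp(-2\eta)\big)\le\frac\pi2 .
\end{equation}
In these coordinates,
\[
\om^*=(\cos\beta\cos\psi,\ \sin\beta,\ \cos\beta\sin\psi),\qquad
\tan\beta=b(\theta)\sinh\eta .
\]
Let $\langle\cdot\rangle$ denote the mean over $\theta$, and put
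\[
I=\int_0^\infty\Big(\beta_\eta^2+\frac{\beta_\theta^2}{\sinh^2\eta}\Big)\dd\eta,
\qquad J=\int_0^\infty\cos^2\beta\dd\eta .
\]
Since $\beta$ does not depend on $\psi$, we infer from \eqref{eq:poisson} that
\begin{equation}\label{eq:IJ}
\begin{gathered}
\int_{\R^3}|\nabla\om^*|^2=4\pi^2\langle I+J\rangle,\\
\int_{\R^3_+}\big(|\nabla\om^*_0|^2+|\nabla\om^*_1|^2\big)
\le2\pi^2\big\langle I+\tfrac12J\big\rangle .
\end{gathered}
\end{equation}
With $q=1+b^2\sinh^2\eta$ we have
\[
\cos^2\beta=\frac1q,\qquad \beta_\eta^2=\frac{b^2\cosh^2\eta}{q^2},\qquad
\frac{\beta_\theta^2}{\sinh^2\eta}=\frac1{16q^2}\le\frac1{16q}.
\]

\emph{Estimate for $J$.} For $b\ne0$ the substitution $t=\tanh\eta$ yields
\[
J=\int_0^1\frac{\mathrm{d}t}{1-(1-b^2)t^2}
=\frac1{\sqrt{1-b^2}}\log\frac{1+\sqrt{1-b^2}}{|b|}
\le\frac{\log(2/|b|)}{\sqrt{1-b^2}} .
\]
The function $|b|$ is uniformly distributed in $[0,\pi/48]$, and $b^2<0.005$.
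Therefore
\[
\langle J\rangle\le\frac{1+\log(96/\pi)}{\sqrt{0.995}}<4.44 .
\]

\emph{Estimate for $I$.} The same substitution gives
\[
\int_0^\infty\beta_\eta^2\dd\eta
=b^2\int_0^1\frac{\mathrm{d}t}{(1-(1-b^2)t^2)^2}=\frac12+\frac{b^2}2J .
\]
Hence $\langle I\rangle\le\frac12+(0.0025+0.0625)\langle J\rangle<0.79$.

The two quantities in \eqref{eq:IJ} are thus at most $4\pi^2\cdot5.23<21\pi^2$ and
$2\pi^2\cdot3.01<60$, respectively.
\end{proof}

\end{document}
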